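\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LHF}{LHF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Alt}{Alt}
\def\ZZ{\mathbb Z}
\def\NN{\mathbb N}
\def\RR{\mathbb R}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\om{\omega}
\def\vp{\varphi}
\def\sa{\mathsf a}
\def\sbb{\mathsf b}
\def\su{\mathsf u}

\begin{document}

\title[Lipschitz harmonic functions and Kleiner's theorem]{Harmonic cocycles, Lipschitz harmonic functions, and the converse of Kleiner's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kleiner, the Lipschitz harmonic functions on a group of polynomial growth form a finite dimensional space. Benjamini, Duminil-Copin, Kozma and Yadin asked whether the converse holds. We show that it does not. We construct a $3$-generated group $G$ which is not virtually nilpotent and a homomorphism $\chi:G\to\ZZ$ such that, on every Cayley graph of $G$, every Lipschitz harmonic function is an affine function of $\chi$. We view Lipschitz harmonic functions as harmonic cocycles with coefficients in $\ell^\infty(G)$ and decompose them, on a sequence of virtually solvable groups, by means of idempotents built from operators commuting with the representation.
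\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finitely generated group and $\mu$ an \emph{admissible} probability measure on $G$, that is, a symmetric one whose support is a finite generating set. A function $f:G\to\RR$ is \emph{harmonic} if $f(g)=\sum_s\mu(s)f(gs)$ for all $g\in G$. It is \emph{Lipschitz} if
$$\Lip(f)=\sup\{|f(gs)-f(g)|: g\in G,\ s\in\supp\mu\}$$
is finite. The same definitions apply to functions on a right $G$-set. We write $\LHF(G,\mu)$ for the space of Lipschitz harmonic functions on $G$. It contains the constants and the homomorphisms $G\to\RR$, and it has dimension at least $2$ when $G$ is infinite (see \cite{ST}).

The main step in Kleiner's proof \cite{Kl} of Gromov's theorem shows that $\LHF(G,\mu)$ is finite dimensional if $G$ has polynomial growth. Benjamini, Duminil-Copin, Kozma and Yadin \cite{BDKY} asked whether this property characterizes the groups of polynomial growth, that is, the virtually nilpotent groups.

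The results known so far pointed to a positive answer. Meyerovitch and Yadin \cite{MY} proved that a virtually solvable or linear group is virtually nilpotent as soon as the larger space $\mathrm{HF}_1(G,\mu)$ of harmonic functions of at most linear growth is finite dimensional. Perl and Yadin \cite{PY} obtained the analogous result for connected groups. Tointon \cite{To} showed that the space of all harmonic functions on an infinite group is finite dimensional exactly when the group is virtually cyclic. By \cite{MPTY}, if the harmonic functions of a given polynomial growth form a finite dimensional space, then they are polynomials on a subgroup of finite index.

Our main result answers the question in the negative, with the smallest possible dimension.

\begin{theorem}\label{T1}
There exist a $3$-generated group $G$ which is not virtually nilpotent and a surjective homomorphism $\chi:G\to\ZZ$ such that
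$$\LHF(G,\mu)=\RR1\oplus\RR\chi$$
for every admissible measure $\mu$ with rational weights. In particular, this holds for the simple random walk on every Cayley graph of $G$.
\end{theorem}

A $1$-cocycle $b$ with coefficients in a representation of $G$ is \emph{harmonic} if $\sum_s\mu(s)b(s)=0$.

\begin{corollary}\label{C1}
Let $G,\chi,\mu$ be as in Theorem~\ref{T1}. Then $G$ is amenable, and every harmonic cocycle with coefficients in an isometric representation of $G$ on a Banach space has the form $g\mapsto\chi(g)v$ for an invariant vector $v$.
\end{corollary}

\begin{remark}
It is conjectured in \cite[\S1]{MY} that $\dim\mathrm{HF}_1<\infty$ implies virtual nilpotence, and in \cite[\S2.3]{MY} that $\dim\LHF<\infty$ implies $\dim\mathrm{HF}_1<\infty$. Our group is a counterexample to one of these two conjectures. We do not know to which one, as we have not determined $\mathrm{HF}_1(G,\mu)$.
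\end{remark}

The group $G$ is a limit of successive quotients. To describe them, call a finitely generated group $\Ga$ \emph{graded} if it is given with a surjective homomorphism $\chi:\Ga\to\ZZ$, and set $K_\Ga=\ker\chi$. For a finitely generated group $F$, let
$$P(F)=\langle t,r,F\mid r^2=[t,rtr]=[t,F]=e\rangle,$$
graded by $\chi(t)=1$ and $\chi(r)=\chi(F)=0$. The subgroup $W=\langle t,r\rangle$ is $\ZZ\wr\ZZ/2$. With $\rho=t(rtr)^{-1}$, the group $\Delta=\langle r,\rho\rangle$ is infinite dihedral, $W=\Delta\rtimes\langle t\rangle$, and $K_{P(F)}=\Delta*F$. In $P(\ZZ)$, we denote the generator of $\ZZ$ by $y$.

\begin{definition}
Let $P$ and $\Ga$ be graded groups. A \emph{$(P,\Ga)$-biset} is a set $Z=P\times X$, where $X$ is a finite set of \emph{sites}, with a transitive right action of $\Ga$ of the form
$$(g,i)\ga=(g\,c(i,\ga),i\ga),\qquad \chi(c(i,\ga))=\chi(\ga).$$
We call $c(i,\ga)$ the \emph{label} of $\ga$ at $i$. An element of $K_\Ga$ is \emph{concentrated at} $i$ if it fixes all sites and has trivial labels outside $i$. The labels at $i$ of these elements form a subgroup $N(Z)$ of $K_P$; by transitivity, it is normal in $P$ and independent of $i$. The biset is \emph{separating} if $K_P/N(Z)$ is solvable.
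\end{definition}

Theorem~\ref{T1} follows by iterating the next result.

\begin{theorem}\label{T2}
Let $\Ga$ be a graded group which has a separating $(P(\ZZ),\Ga)$-biset. Let $\mu$ be an admissible measure on $\Ga$, $k\in K_\Ga$, and $\varepsilon>0$. Then $\Ga$ has a graded quotient $\Ga'$ which has a separating $(P(\ZZ),\Ga')$-biset and satisfies
$$|f(k)-f(e)|\le\varepsilon\Lip(f)\qquad\text{for all}\quad f\in\LHF(\Ga',\mu).$$
\end{theorem}

Our approach has a parallel in Bekka's paper \cite{Be}. There, the harmonic cocycles of a unitary representation are treated as a module over the commutant, so that projections of the commutant cut a harmonic cocycle into harmonic pieces. The formula $b(g)(h)=f(hg)-f(h)$ identifies $\LHF(G,\mu)/\RR1$ with the space of harmonic cocycles for the right regular representation on $\ell^\infty(G)$, and the left translations commute with this representation. On suitable virtually solvable quotients of $\Ga$, averages of left translations cut a Lipschitz harmonic function into one piece for each site. The partial sums of these pieces satisfy a bound \emph{independent of the number of sites} (Proposition~\ref{P1}). We then build bisets on which each piece varies much faster along $t$ than along $K_\Ga$, and we estimate the pieces with the orthogonal projection onto harmonic cocycles, also used in \cite{Be} (Lemma~\ref{Lproj}).

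Bisets are borrowed from the theory of self-similar groups \cite{Ne}. Alternating between amenable and non-amenable approximations is a known way to build groups, see for instance \cite{Er}. The approximation of a wreath product used in Lemma~\ref{Lapprox} is in the spirit of \cite{Ba}.

\section{Splitting Lipschitz harmonic functions}

Replacing $\mu$ by $(\mu+\delta_e)/2$ changes neither $\LHF$ nor $\Lip$, so we always assume that $\mu(e)>0$. An element \emph{acts trivially} at a site if it fixes this site and has trivial label there.

\subsection{Composition of bisets}
Let $Z=P\times X$ be a $(P,\Ga)$-biset and $Y$ a transitive right $P$-set. Then $Y\times X$ is a transitive right $\Ga$-set, for $(\xi,i)\ga=(\xi c(i,\ga),i\ga)$. If $Y=P'\times X'$ is a $(P',P)$-biset, we get a $(P',\Ga)$-biset with sites $X'\times X$, the \emph{composite} of $Y$ and $Z$.

\begin{lemma}\label{Lcomp}
(i) A composite of separating bisets is separating.

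(ii) If $F$ is generated by an element $y$ and finitely many involutions, there is a separating $(P(F),P(\ZZ))$-biset.
\end{lemma}

\begin{proof}
(i) Let $N(Z)$ contain the $m$-th derived subgroup $K_P^{(m)}$, and let $S\le K_P$ consist of the elements concentrated at a given site of $Y$. Then $S^{(m)}\le N(Z)$, so the group $N(\cdot)$ of the composite contains $N(Y)^{(m)}$.

(ii) Consider the following homomorphisms $W\to P(F)$, all fixing $t$: the inclusion, and those sending $r$ to one of the given involutions. List each of them twice, as $\theta_1,\dots,\theta_m$. Take $X=\ZZ/q$ with $q>2^{m+2}$. An element $w\in W$ fixes all sites, with label $\theta_j(w)$ at $2^j$ and $t^{\chi(w)}$ elsewhere. The element $y$ acts by $i\mapsto i+1$, with label $y$ at $-1$ and trivial labels elsewhere. This defines a biset $Z$.

Let $w,w'\in\Delta$, $j\ne j'$ and $n\in\ZZ$. The only site at which both $w$ and the conjugate of $w'$ by $y^{2^j-2^{j'}+nq}$ can have a non-trivial label is $2^j$. Taking their commutator gives $[\theta_j(w),y^{-n}\theta_{j'}(w')y^n]\in N(Z)$. Hence $K_{P(F)}/N(Z)$ is metabelian.
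\end{proof}

\subsection{A virtually solvable quotient}
Let $B=B_0\rtimes\Alt(5)$, where $B_0\le\ZZ^5$ consists of the vectors with sum $0$. The conjugates of $\Alt(5)$ generate $B$, so $B$ is perfect and generated by finitely many involutions. It acts transitively, on the right, on $V=\ZZ\times\{1,\dots,5\}$: the five columns are translated by $B_0$ and permuted by $\Alt(5)$. Set
$$A=(\Delta^{(V)}\rtimes B)\rtimes\langle t\rangle,$$
where $t$ centralizes $B$ and acts on each copy of $\Delta$ as it does in $W$. Identifying $\Delta$ with its copy at $o=(0,1)$ gives a surjection $P(B)\to A$. Its kernel is normally generated by the commutators $[\Delta,\beta]$ with $o\beta=o$ and $[\Delta,\beta^{-1}\Delta\beta]$ with $o\beta\neq o$, for $\beta\in B$.

\begin{lemma}\label{Lapprox}
There are separating $(P(\ZZ),P(B))$-bisets $Z_q$ such that every element in the kernel of $P(B)\to A$ acts trivially on $Z_q$ for all large $q$.
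\end{lemma}

\begin{proof}
Let $X_q=\{0,\dots,q-1\}\times\{1,\dots,5\}$. Identify $(nq+m,j)\in V$ with $(y^n,(m,j))$. This gives an action of $B$ on $X_q$ with labels in $\langle y\rangle$. Let $w\in W$ fix all sites, with label $w$ at $o$ and $t^{\chi(w)}$ elsewhere. We get a biset $Z_q$, which is separating since $\Delta\le N(Z_q)$. Each of the normal generators above acts trivially once $q$ is large.
\end{proof}

Let $\Pi=[K_A,K_A]$. It has index $4$ in $K_A$ and is the normal closure of $B$. So $\Pi$ is finitely generated, perfect and amenable. Write $\Delta'=\langle\rho^2\rangle$ for the derived group of $\Delta$, and consider the chain of normal subgroups of $A$
$$\Pi_0=\{e\}\le\Pi_1=\Delta'^{(V)}\le\Pi_2\le\Pi_3=\Pi_2\rtimes B_0\le\Pi_4=\Pi,$$
where $\Pi_2$ consists of the configurations whose product over each column lies in $\Delta'$. Modulo $\Pi_{m-1}$, the group $\Pi_m$ is generated by the following \emph{basic} elements: configurations supported in one column if $m=1,2$; the vectors $e_i-e_j$ if $m=3$; configurations and $3$-cycles if $m=4$.

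Denote by $\bar g\in B$ the image of $g\in A$. For a basic $k\in\Pi_m$, choose $v\in V$ fixed by $\bar k$, in the column supporting $k$ if $m\le2$. Let $h_k(g)$ be the $\ZZ$-coordinate of $v\bar g$. Then $h_k(kg)=h_k(g)$ and, for the word length of $\Pi$,
\begin{equation}\label{short}
g^{-1}kg\,\Pi_{m-1}\ \text{ contains an element of length }\le C_k(1+|h_k(g)|).
\end{equation}
Indeed, for $m\le2$ the configuration $g^{-1}kg$ is supported within bounded distance of $v\bar g$ in its column, and modulo $\Pi_{m-1}$ its entries lie in a fixed finite set. For $m\geq3$, the element $k$ has finitely many conjugates modulo $\Pi_{m-1}$.

\subsection{The splitting}
Let $P(B)\times X$ be a separating $(P(B),\Ga)$-biset and $\mu$ an admissible measure on $\Ga$. Let $\bar\Ga$ be the quotient of $\Ga$ which acts faithfully on $A\times X$.

\begin{proposition}\label{P1}
Every $f\in\LHF(\bar\Ga,\mu)$ is a sum $f=f_*+\sum_{i\in X}f_i$ of harmonic functions such that $f_*$ factors through $\chi$, the value $f_i(\ga)$ depends only on $(e,i)\ga$, and
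$$\Lip\Big(\sum_{i\in J}f_i\Big)\le2\Lip(f)\qquad\text{for all}\quad J\subset X.$$
\end{proposition}

\begin{proof}
As $\Pi$ is perfect and the biset is separating, $\bar\Ga$ contains a copy $\Pi^i$ of $\Pi$ concentrated at $i$, for every site $i$. These copies commute. Write $(kf)(\ga)=f(k\ga)$. We first show that, for $i\ne j$,
\begin{equation}\label{mixed}
(k-1)(k'-1)f=0\qquad\text{for all}\quad k\in\Pi^i,\ k'\in\Pi^j.
\end{equation}
We prove this for $k\in\Pi_m^i$ and $k'\in\Pi^j_{m'}$ by induction on $m+m'$, the case $mm'=0$ being trivial. In each variable, the elements satisfying \eqref{mixed} form a group. So we may assume that $k$ and $k'$ are basic.

\emph{First step: a weight.} The increments of the functions $h_k(c(i,\ga))$ and $h_{k'}(c(j,\ga))$ along an edge $(\ga,\ga s)$ depend only on $s$ and on a state in a finite transitive $\bar\Ga$-set, namely two sites and two columns. As $\mu$ is symmetric, their drifts have mean zero over the states. Adding functions of the state, we therefore obtain harmonic functions $h,h'$, which are invariant under $k$ and $k'$.

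No non-trivial combination of $h$ and $h'$ is bounded, since $\bar\Ga$ contains $\Pi^i\times\Pi^j$. So their one-step covariance matrix, averaged over the states, is positive definite. By the ergodic theorem for finite Markov chains, there are $n_0$ and $\theta<1$ such that, from any starting point, the covariance matrix $(\sigma_{ab})$ of their increments in $n_0$ steps is positive definite with $|\sigma_{12}|\le\theta\sqrt{\sigma_{11}\sigma_{22}}$. Let $R_0$ bound these increments. Fix $\alpha\in(1/2,1)$ with $\alpha\theta<1-\alpha$ and set
$$\Phi_n=(UU')^\alpha,\qquad U=|h|+n,\quad U'=|h'|+n.$$
Where $|h|,|h'|>R_0$, Taylor's formula shows that $\sum_s\mu^{*n_0}(s)\Phi_n(\ga s)/\Phi_n(\ga)$ equals
$$1-\frac{\alpha(1-\alpha)}2\Big(\frac{\sigma_{11}}{U^2}+\frac{\sigma_{22}}{U'^2}\Big)\pm\alpha^2\frac{\sigma_{12}}{UU'}+O(U^{-3}+U'^{-3}),$$
which is less than $1$ if $n$ is large.

\emph{Second step: a maximum principle.} Let $\mathcal E$ be the space of harmonic functions $w$ which are invariant under $\Pi^i_{m-1}\times\Pi^j_{m'-1}$ and satisfy $w=O(1+\min(|h|,|h'|))$. By induction, the Lipschitz function $(k'-1)f$ is $\Pi_{m-1}^i$-invariant, and symmetrically for $(k-1)f$. With \eqref{short}, this gives $w_0=(k-1)(k'-1)f\in\mathcal E$. The elements $k,k'$ act on $\mathcal E$ by isometries for $\|w\|_n=\sup|w|/\Phi_n$. Set $T=(1+k)/2$ and $T'=(1+k')/2$.

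Let $w\in\mathcal E$. Since $\alpha>1/2$, the ratio $|w|/\Phi_n$ tends to $0$ as $|h|+|h'|\to\infty$. By the first step, its supremum is therefore approached at points $\ga$ where $|h|\le R_0$ or $|h'|\le R_0$. In the first case, \eqref{short} gives $w(k\ga)=w(\ga\kappa)$ with $\kappa$ in a fixed finite set. Some fixed convolution power of $\mu$ dominates $p(\delta_e+\delta_\kappa)/2$ for all these $\kappa$, with $p>0$. The mean value property for this power yields
$$|w(\ga)|/\Phi_n(\ga)\le(1-p)(1+C/n)\|w\|_n+p\|Tw\|_n.$$
The second case is symmetric. Hence $(1-C'/n)\|w\|_n\le\max(\|Tw\|_n,\|T'w\|_n)$, with $C'$ independent of $n$ and $w$. Iterating $n$ times, we get for large $n$
$$\|w\|_n\le C''\max_{0\le a\le n}\|T^aT'^{\,n-a}w\|_n.$$

Apply this to $w=(k-1)^5(k'-1)^5w_0$. The coefficients of the polynomial $T^a(k-1)^5$ have $\ell^1$-norm $O(a^{-5/2})$, and $\|w_0\|_n\le\|w_0\|_1$. So $w(\ga)=O(n^{2\alpha-5/2})$ for each fixed $\ga$, that is, $(k-1)^6(k'-1)^6f=0$. Since $k$ and $k'$ commute and $f$ is Lipschitz, $(k'-1)^6f$ is bounded on each orbit of $k$. A bounded polynomial on $\ZZ$ is constant, so $(k-1)(k'-1)^6f=0$. The same argument for $k'$ gives \eqref{mixed}.

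\emph{Third step: the idempotents.} We may assume $f(e)=0$. Using an invariant mean on $\Pi^i$, set
$$E_if(\ga)=\operatorname*{mean}_{k\in\Pi^i}\big(f(k\ga)-f(k)\big).$$
This function is harmonic and $\Lip(E_if)\le\Lip(f)$. For $k\in\Pi^i$, the function $(k-1)E_if$ is a constant depending additively on $k$. As $\Pi$ is perfect, $E_if$ is $\Pi^i$-invariant. By \eqref{mixed}, $f_i=f-E_if$ is $\Pi^j$-invariant for $j\ne i$, so $E_jf_i=f_i$. Induction on $|J|$ now gives
$$\sum_{i\in J}f_i=f-\Big(\prod_{i\in J}E_i\Big)f.$$
This proves the estimate, and shows that $f_*=f-\sum_if_i$ is invariant under $\prod_i\Pi^i$.

Finally, $\prod_{j\ne i}\Pi^j$ has finite index in the stabilizer of $(e,i)$, and $\prod_j\Pi^j$ has finite index in $K_{\bar\Ga}$. Each of these pairs $H_0\le H_1$ has finitely many conjugates, so the fibres of $H_0\backslash\bar\Ga\to H_1\backslash\bar\Ga$ have bounded diameter. Subtracting from a Lipschitz harmonic function on $H_0\backslash\bar\Ga$ its averages over the fibres leaves a bounded harmonic function $u$ with zero averages. After a fixed number of steps, the law of the walk dominates $p'>0$ times the uniform measure on its starting fibre. So $\|u\|_\infty\le(1-p')\|u\|_\infty$ and $u=0$. Thus $f_i$ and $f_*$ have the required invariance.
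\end{proof}

\section{Harmonic functions over Schreier graphs}

In this section, we fix an admissible measure $\mu$ on $\Ga$ and a $(P,\Ga)$-biset $P\times\Omega$, where $P=P(F)$. For a transitive right $P$-set $Y$, a \emph{function over $Y$} is a function on the $\Ga$-set $Y\times\Omega$. Let $R$ bound the word lengths of the labels of the elements of $\supp\mu$. By transitivity, for $g\in P$ and $\om,\om'\in\Omega$ there is $\ga\in\Ga$ with
\begin{equation}\label{move}
(\xi,\om)\ga=(\xi g,\om')\qquad\text{for all $Y$ and all}\quad\xi\in Y.
\end{equation}
So $Y\times\Omega$ is quasi-isometric to the Schreier graph of $Y$, with constants independent of $Y$. A \emph{deck group} is a group acting freely on the left on $Y$ and commuting with $P$. For an element $\lambda$ of such a group, we write $\lambda u=u\circ\lambda$.

The first lemma is well known; (ii) is the argument of Lyons and Sullivan \cite{LS}.

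\begin{lemma}\label{Lliou}
Let $\Lambda$ be an abelian deck group such that $\Lambda\backslash Y$ has at most quadratic growth.

(i) A harmonic function over $\Lambda\backslash Y$ which is bounded on one side is constant.

(ii) A bounded harmonic function over $Y$ is constant.
\end{lemma}

\begin{proof}
The walk over $\Lambda\backslash Y$ is recurrent (see \cite{Wo}), which gives (i). The walk over $Y$ therefore visits a given $\Lambda$-orbit infinitely often and induces an irreducible random walk on $\Lambda$. Bounded harmonic functions for such a walk are constant, by the Choquet--Deny theorem. Optional stopping gives (ii).
\end{proof}

A \emph{ray} in $Y$ is a sequence of distinct points $\xi_0,\xi_1,\dots$ such that, for $n\ge1$, the neighbours of $\xi_n$ other than itself are $\xi_{n-1}$ and $\xi_{n+1}$. The \emph{flux} of a harmonic function $u$ through a finite set of oriented edges $(\zeta,\zeta s)$ is the sum of the numbers $\mu(s)(u(\zeta s)-u(\zeta))$. The flux out of a finite set is zero. So the flux along a ray is well defined.

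\begin{lemma}\label{Lray}
Let $u$ be a Lipschitz harmonic function over $Y$. Over a ray, either $|u|$ is bounded by its maximum over $\xi_0,\dots,\xi_R$, or $u$ tends to $+\infty$ or to $-\infty$. In the last two cases, the flux of $u$ along the ray is not zero.
\end{lemma}

\begin{proof}
Set $u_n=u(\xi_n,\om)$ for a fixed $\om$. By the maximum principle, for $n'<n<n''$ the number $u_n$ lies between $u_{n'}$ and $u_{n''}$, up to a bounded error. So $u$ is bounded over the ray or has an infinite limit. If it is bounded, the stated bound follows from recurrence and optional stopping. If $u\to+\infty$, the flux can be computed through the boundary of $\{u\le c\}$ in the ray, for $c$ large, and so is positive. The case $u\to-\infty$ is symmetric.
\end{proof}

The next lemma bounds the correction made by the orthogonal projection onto harmonic cocycles. The bound does not involve the size of the cocycle at $t$.

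\begin{lemma}\label{Lproj}
Let $\Lambda$ be a deck group such that $t$ acts trivially on $\Lambda\backslash Y$. Let $\phi:Y\to\RR$ be such that $(\lambda-1)\phi$ is constant for every $\lambda\in\Lambda$. Assume that
$$\sum_{\xi\in\Lambda\backslash Y}|\phi(\xi g)-\phi(\xi)|^2\le E$$
when $g$ is $r$, $\rho$ or a generator of $F$. Then there is a function $\psi$ over $\Lambda\backslash Y$, of Dirichlet energy at most $CE$, such that $\Theta=\phi-\psi$ is harmonic over $Y$. In particular,
$$|\Theta(\zeta k)-\Theta(\zeta)|\le C_k\sqrt E\qquad\text{for all}\quad k\in K_\Ga,\ \zeta\in Y\times\Omega.$$
The constants do not depend on $Y$, $\Lambda$ or $\phi$.
\end{lemma}

\begin{proof}
All sums and norms are taken over $\Lambda\backslash Y$. Write $\pi(g)u(\xi)=u(\xi g)$ and $\sigma=\pi(t)\phi-\phi$. If $\xi t=\lambda\xi$, then $\sigma(\xi)$ is the constant $(\lambda-1)\phi$. It follows that $\sigma$ is invariant under $t$ and $F$, and that
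$$\sigma(\xi)-\sigma(\xi r)=\phi(\xi t)-\phi(\xi rtr).$$
As $t=rtr\rho$, we get $\|\pi(r)\sigma-\sigma\|_2\le\sqrt E$. By induction on the length of $g\in P$,
\begin{equation}\label{beta}
\|\pi(g)\phi-\phi-\chi(g)\sigma\|_2\le C_g\sqrt E.
\end{equation}

Let $u$ be finitely supported over $\Lambda\backslash Y$, with gradient $du$, and set $u_\om=u(\cdot,\om)$. By \eqref{move}, $\|\pi(g)u_\om-u_\om\|_2\le C_g\|du\|_2$. For finitely supported $u'$, the pairing $\langle\sigma,\pi(g)u'-u'\rangle$ vanishes if $g\in F\cup\{t^{\pm1}\}$. For $g=r$, it equals $-\frac12\langle\pi(r)\sigma-\sigma,\pi(r)u'-u'\rangle$. Telescoping along a word gives
\begin{equation}\label{pair}
|\langle\sigma,\pi(g)u_\om-u_\om\rangle|\le C_g\sqrt E\,\|du\|_2\qquad\text{for all}\quad g\in P.
\end{equation}
By \eqref{beta} and \eqref{pair}, up to an error of at most $C\sqrt E\|du\|_2$, the Dirichlet pairing $\langle d\phi,du\rangle$ equals
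$$\sum_s\mu(s)\chi(s)\sum_\om\langle\sigma,u_{\om s}-u_\om\rangle.$$
This sum is zero, since $s$ permutes $\Omega$. So $du\mapsto\langle d\phi,du\rangle$ is represented by an element $d\psi$, of norm at most $C\sqrt E$, in the closure of the space of such gradients. Then $\phi-\psi$ is harmonic. The last claim follows from \eqref{beta} and the bound on $\|d\psi\|_2$.
\end{proof}

\section{Proofs of the main results}

Let $F_1=\langle y\rangle*\langle z_1\rangle*\langle z_2\rangle*\langle d\rangle$, where $y$ has infinite order and $z_1,z_2,d$ are involutions. Set $P_1=P(F_1)$, $z=z_1z_2$, and
$$Q=P_1/\langle\!\langle r,d,[y,z_1],[y,z_2]\rangle\!\rangle=\langle t\rangle\times\langle y\rangle\times\langle z_1,z_2\rangle.$$
We use two bisets. The first one deals with functions which factor through the virtually abelian group $Q$. The second one reduces the general case to this one.

\subsection{Ramps}
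Let $\tau_0=t,\tau_1,\dots,\tau_n$ be elements of some $P(F)$ with $\chi(\tau_j)=1$, any two consecutive ones commuting. The \emph{ramp} with these labels has the sites $0,\dots,2n+1$, on which $t$, $r$ and an involution $d$ act as follows:
\begin{itemize}
\item $t$ fixes all sites, with label $\tau_j$ at $2j$ and $2j+1$;
\item $d$ exchanges $2j$ and $2j+1$, with trivial labels;
\item $r$ exchanges $2j-1$ and $2j$ for $1\le j\le n$, with trivial labels; it acts trivially at $2n+1$ and fixes $0$ with label $r$.
\end{itemize}
The relations $r^2=d^2=[t,rtr]=[t,d]=e$ hold, and $\langle r,d\rangle$ is transitive on the sites. We will use the elementary inequality
\begin{equation}\label{elem}
\frac1{M+1}\sum_{j=0}^M|c+\lambda j|\ge\frac{M|\lambda|}4\qquad(c,\lambda\in\RR).
\end{equation}

Let $P_0=P(F_1*\langle d_0\rangle)$, where $d_0$ is an involution. Let $X_M$ be the ramp with labels
$$t,\ ty,\dots,ty^M,\ ty^{M-1},\dots,t,\ tz,\dots,tz^M$$
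in $P_1$, with $d_0$ in the role of $d$. Let $g\in F_1$ fix $0$ with label $g$ and act trivially at the other sites. This makes $P_1\times X_M$ a $(P_1,P_0)$-biset. It is separating, because $F_1$ is concentrated at $0$ and $\Delta$ is solvable.

\begin{proposition}\label{P2}
Fix an admissible measure $\mu$ on $\Ga$, a $(P_0,\Ga)$-biset $P_0\times\Omega$, and $k\in K_\Ga$. For $(i,\om)\in X_M\times\Omega$, let $\vp_{i,\om}$ be harmonic over $Q\times X_M$ and set $f_{i,\om}(\ga)=\vp_{i,\om}((e,i,\om)\ga)$. If all partial sums of $f=\sum f_{i,\om}$ are $2$-Lipschitz, then
$$|f(k)-f(e)|\le C/\sqrt M,$$
where $C$ depends only on the fixed data.
\end{proposition}

\begin{proof}
The deck group $\Lambda=\langle t,y,z\rangle\cong\ZZ^3$ has finitely many orbits. Write the elements of $Q$ as $t^qy^mz^nz_1^\epsilon$ with $\epsilon\in\{0,1\}$. Lemma~\ref{Lproj} applies to the functions $m$ and $n$, with $E\le CM$, and gives harmonic functions $\Theta_y$ and $\Theta_z$.

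For $\lambda\in\Lambda$, the function $(\lambda-1)\vp_{i,\om}$ is bounded, hence constant by Lemma~\ref{Lliou}. Since $\Lambda$-invariant harmonic functions are constant,
$$\vp_{i,\om}=c_{i,\om}\chi+\alpha_{i,\om}\Theta_y+\beta_{i,\om}\Theta_z+\text{constant}.$$
Therefore $|f(k)-f(e)|\le C\sqrt M\sum(|\alpha_{i,\om}|+|\beta_{i,\om}|)$.

Fix $\om$. All sums $\sum_i\pm f_{i,\om}$ are $4$-Lipschitz, so \eqref{move} gives
$$\sum_i|\vp_{i,\om}((e,i)gt,\om)-\vp_{i,\om}((e,i)g,\om)|\le C\qquad\text{for all}\quad g\in P_0.$$
The $i$-th term is $|c_{i,\om}+j\alpha_{i,\om}|$ if the label of $t$ at $ig$ is $ty^j$. It is at least $\big||c_{i,\om}|-j|\beta_{i,\om}|\big|$ if this label is $tz^j$. Average over representatives $g$ of the image of $P_0$ in the symmetric group of $X_M$. Each $ig$ is then uniformly distributed, and \eqref{elem} gives $\sum_i(|\alpha_{i,\om}|+|\beta_{i,\om}|)\le C/M$.
\end{proof}

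\subsection{The comb}
Let $M,N,D,L$ be positive integers with $D>M$ even and $L>4N$. We define a $(P(\ZZ),P_1)$-biset $P(\ZZ)\times X$, the \emph{comb}.

Start with the sites $(p,l)$, where $0\le l\le D$ is the \emph{level} and $p\in\ZZ/L$ is the \emph{position}, represented by an integer in $(-L/2,L/2]$. The sites with position $p$ form the \emph{tooth} $p$. For $1\le p\le N$, add a ramp with labels $t,t\rho,\dots,t\rho^M$, whose site $0$ is $(p,D)$. The generators act as follows:
\begin{itemize}
\item $t,r,d$ act on the ramps as above; at all other sites, $r$ and $d$ act trivially, and $t$ fixes the site with label $t$;
\item in each tooth, $z_1$ exchanges the levels $2j$ and $2j+1$, and $z_2$ exchanges the levels $2j+1$ and $2j+2$; unpaired levels are fixed and all labels are trivial;
\item $y$ maps $(p,l)$ to $(p+v(l),l)$, where $v(l)=\max(M-l,0)$, with the label $y^n$ for which $p+v(l)-nL\in(-L/2,L/2]$;
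\item $y,z_1,z_2$ act trivially at the sites outside the teeth.
\end{itemize}
The relations of $P_1$ hold. Let $y_*$ be a conjugate of $y$ by an element of $\langle z_1,z_2\rangle$ which shifts the level $D$ by one. Then $t,r,y_*^L$ fix each of the sites $(1,D),\dots,(N,D)$, with labels $t,r,y$. In particular, the action on $P(\ZZ)\times X$ is transitive.

The comb is separating. Indeed, $[r,y_*^L]$ has label $[r,y]$ at these $N$ sites and acts trivially at all others. Conjugating by $t,r,y_*^L$ and taking products, we may replace $[r,y]$ by any element of its normal closure $S$ in $P(\ZZ)$. The commutator of one such element with the conjugate of another by $y_*^{N-1}$ is concentrated at $(N,D)$. So the group $N(\cdot)$ of the comb contains $[S,S]$, and $P(\ZZ)/S\cong W\times\ZZ$ is solvable.

Fix an admissible measure $\mu$ on $\Ga$ and a $(P_1,\Ga)$-biset $P_1\times\Omega$. A function $f$ on $P_1\times\Omega$ is \emph{split by the comb} if
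$$f=\sum_{i\in X}f_i,\qquad f_i(g,\om)=\vp_i((e,i)g,\om),$$
where the $\vp_i$ are harmonic over $P(\ZZ)\times X$ and all partial sums of $\sum f_i$ are $2$-Lipschitz.

\begin{proposition}\label{P3}
Let $\kappa$ be in the kernel of $P_1\to Q$. Let $\delta(M,N,D,L)$ be the supremum of $|f(g\kappa,\om)-f(g,\om)|$ over all $(g,\om)$ and all $f$ split by the comb. Then, for $M$ large,
$$\limsup_{N\to\infty}\ \limsup_{D\to\infty}\ \limsup_{L\to\infty}\ \delta(M,N,D,L)\le C/\sqrt M,$$
where $C$ does not depend on $M$.
\end{proposition}

\begin{proof}
Constants $C$ are independent of $M,N,D,L$, and constants $C_M$ are independent of $N,D,L$. A left translate of a split function is split, so we may take $g=e$. We fix $M$, choose almost extremal functions, and normalize all $f_i$ to vanish at a base point. Limits are pointwise limits along subsequences, taken in the order $L,D,N$.

Let $\ell$ be the word length of $\kappa$; we assume $M\ge\max(\ell,4)$. As $\kappa$ is trivial in $Q$, it acts trivially at all sites, except possibly those of the following two kinds:
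\begin{itemize}
\item the sites of level $l\le M+\ell$; for these, set $h_l=\sum_pf_{(p,l)}$;
\item the sites of position $1\le p\le N$ lying in a ramp or at most $\ell$ levels below it; write them as $(p,\nu)$ and set $h_\nu=\sum_{p=1}^Nf_{(p,\nu)}$.
\end{itemize}
The number of functions $h_l,h_\nu$ depends only on $M$ and $\ell$. Only they contribute to $f(\kappa,\om)-f(e,\om)$.

Three $P_1$-sets occur in the limits.
\begin{itemize}
\item $Y_1=\ZZ\times\ZZ\times\NN$, with points $(q,p,l)$. Here $t$ adds $1$ to $q$, $y$ adds $v(l)$ to $p$, $z_1,z_2$ act on $l$, and $r,d$ act trivially. The unit shifts $\sa$ of $q$ and $\su$ of $p$ generate a deck group.
\item $Y_2=W\times X_2$, where $X_2$ is one ramp with an infinite tooth below it, and $y$ acts trivially.
\item $Y_3=W\times X_3$, where $X_3$ is defined as $X$, but with positions in $\ZZ$ and trivial labels for $y$.
\end{itemize}
An element which fixes $(0,0,l)\in Y_1$ acts trivially at all sites of level $l$ when $D$ is large. So the limit of $h_l$, or of any of its partial sums, is a $2$-Lipschitz harmonic function over $Y_1$. Similarly, the limit of $h_\nu$ is a function over $Y_2$, and the limit of $f_{(p,\nu)}$ in $L$ alone is a function over $Y_3$.

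The group $W$ is a deck group of $Y_2$ and $Y_3$. We write $\sa,\sbb$ for the left multiplications by $t$ and $rtr$, and set $\Lambda=\langle\sa,\sbb\rangle$. At the sites of the teeth, $t$ acts as $\sa$ on the sheet $\Lambda$ and as $\sbb$ on the sheet $\Lambda r$.

\medskip\noindent
\emph{First step: neighbouring teeth.} Let $P_1^-=\langle t,r,d,z_1,z_2\rangle$; this group preserves positions. Consider finitely many points $\xi_j$ of the comb, or of $Y_3$, with a common level and with positions $p_j$. Assume that the $p_j$ and $p_j+1$ are all in $[1,N]$, or all outside $[1,N]$. Let $\xi_j^+$ be the image of $\xi_j$ under a conjugate of $y$ by $\langle z_1,z_2\rangle$ which shifts this level by one. Let $\vp_j$ be harmonic functions such that $(g,\om)\mapsto\sum_j\vp_j(\xi_jg,\om)$ is $C$-Lipschitz. We claim that
\begin{equation}\label{teeth}
\Big|\sum_j\big(\vp_j(\xi_j^+g,\om)-\vp_j(\xi_jg,\om)\big)\Big|\le C_M\qquad\text{for all}\quad g\in P_1^-.
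\end{equation}

Indeed, all the pointed orbits $\xi_jP_1^-$ and $\xi_j^+P_1^-$ are isomorphic to a single one, $O$, on which we let $y$ act trivially. The sum in \eqref{teeth} is a function $w$ over $O$, harmonic outside the levels $\le M+R$. If $g'\in P_1^-$ takes the site of $\xi_jg$ to the level $M-1$, then $\xi_j^+g=\xi_jg\,g'yg'^{-1}$ for all $j$. So $w$ is bounded, and $|w|\le C_M$ on the levels $\le M+R$. The walk reaches these levels almost surely, as $O$ has finitely many sites. Optional stopping gives \eqref{teeth}.

\medskip\noindent
\emph{Second step: in the limit, $(\su-1)h_l$ is a constant $\lambda_l$.} Fix $n\in\ZZ$ and consider the points of $Y_1$ with position $n$. Divide the terms $f_{(p,l)}$ of $h_l$ into those for which $p+n$ and $p+n+1$ are both in $[1,N]$, those for which both are outside, and the two terms $p=-n$ and $p=N-n$. By \eqref{teeth}, the first two partial sums contribute at most $C_M$ to $|(\su-1)h_l|$ at these points.

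Let $h$ be the limit of one of the two remaining terms and $w=(\su-1)h$. By \eqref{teeth}, $|w|\le C_M$ at all positions other than $n$. The function $(\sa-1)h$ is bounded, hence constant by Lemma~\ref{Lliou}. So $w$ is a function over $\langle\sa\rangle\backslash Y_1$. This graph has quadratic growth, and its tooth $n$ is eventually a ray. By Lemma~\ref{Lray}, $w$ is bounded on one side. By Lemma~\ref{Lliou}, it is constant, so $|w|\le C_M$ at the position $n$ as well.

Thus $(\su-1)h_l$ is bounded, uniformly in $n$. It is constant by Lemma~\ref{Lliou}.

\medskip\noindent
\emph{Third step: the limit of $h_\nu$.} Define $\phi$ on $Y_2$ to be $(m-n)/2$ at the points whose $W$-coordinate is $t^m(rtr)^n$ or $t^m(rtr)^nr$. Lemma~\ref{Lproj} applies with $E\le CM$ and gives a harmonic function $\Theta$. Since $\phi\circ r=-\phi$ and $d\psi$ is canonically defined, $\Theta\circ r+\Theta$ is constant. We claim that, in the limit,
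\begin{equation}\label{lin}
h_\nu=c_\nu\chi+\lambda_\nu\Theta+\text{constant}.
\end{equation}

First let $L\to\infty$. We get $2$-Lipschitz harmonic functions $\vp_1,\dots,\vp_N$ over $Y_3$ such that their sum
$$h(g,\om)=\sum_p\vp_p(\xi_pg,\om),\qquad\xi_p=(e,(p,\nu)),$$
is $2$-Lipschitz. For $w\in W$, there is $g\in P_1^-$ with $w\xi_p=\xi_pg$ for all $p$. So the family $(w\vp_p)_p$ has the same properties.

On the teeth, $(\sa-1)\vp_p$ is bounded on one sheet and $(\sbb-1)\vp_p$ on the other. Both are bounded on each $\Lambda$-orbit, and the ramps contain finitely many orbits. Hence $(\sa-1)(\sbb-1)\vp_p$ is bounded, and so constant by Lemma~\ref{Lliou}. The constant is $0$, because $(\sbb-1)\vp_p$ is bounded on $\Lambda$-orbits.

Let $\vp_p'$ be the average of the translates $\sa^n\vp_p$, normalized at a base point, for an invariant mean on $\ZZ$. Then $\vp_p-\vp'_p$ is $\sbb$-invariant and $(\sa-1)\vp_p'$ is a constant $c_p$. The numbers $c_p$ and $\sum_pc_p$ are increments of $2$-Lipschitz functions along $t$, so they are at most $C$ in absolute value. The two families
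$$(\vp'_p-c_p\chi)_p\qquad\text{and}\qquad((\vp_p-\vp_p')\circ r)_p$$
are $\sa$-invariant. The class of functions in \eqref{lin} is stable under $r$. It therefore suffices to prove \eqref{lin} when all $\vp_p$ are $\sa$-invariant, and they and $h$ are $C$-Lipschitz.

Fix a coset of $\langle\sa\rangle$ in the sheet $\Lambda$. It determines a copy of the teeth in $\langle\sa\rangle\backslash Y_3$ and a ray in $\langle\sa\rangle\backslash Y_2$. Let $\Psi(p,p')$ be the flux of $\vp_p$ along the tooth $p'$ of this copy, towards the level $0$. It vanishes if $p'\notin[1,N]$, since such a tooth is a dead end.

Consider the finite set of points of this copy with level $\le D/2$ and position in $[p-2N,p+2N]$. The flux out of it is zero, so $\sum_{p'}\Psi(p,p')$ is the flux of $\vp_p$ through the edges which leave this interval of positions. There are at most $C_M$ such edges. As $p$ varies, corresponding edges are reached from the points $(\xi_p,\om)$ by one and the same element of $\Ga$. Summing over $p$ therefore gives at most $C_M$ increments of $h$, and
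\begin{equation}\label{flux}
\Big|\sum_{p,p'=1}^N\Psi(p,p')\Big|\le C_M.
\end{equation}

Now let $D\to\infty$, and let $1\le p'<N$. By \eqref{teeth}, the difference between the restrictions of $\vp_p$ to the positions $p'+1$ and $p'$ converges to a bounded harmonic function over $Y_2$, that is, to a constant. Hence $\Psi(p,p'+1)-\Psi(p,p')\to0$. The flux of $h$ along our ray is the limit of $\sum_p\Psi(p,p)$, so by \eqref{flux} it is at most $C_M/N$ in absolute value. After letting $N\to\infty$, the function $h$ has zero flux along every ray of the sheet $\Lambda$.

The function $(\sbb-1)h$ is bounded on the sheet $\Lambda r$ and within bounded distance of the ramps. By Lemma~\ref{Lray}, it is bounded everywhere, and so constant. The function $\Theta-\chi/2$ is $\sa$-invariant and satisfies $(\sbb-1)(\Theta-\chi/2)=-1$. It also has zero flux along these rays, because $\phi-\chi/2$ is constant on each of them and $\psi$ has finite energy.

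So, for a suitable $\lambda$, the function $h-\lambda(\Theta-\chi/2)$ is defined over $\Lambda\backslash Y_2$. This graph is the union of a finite set and two rays. The flux along one ray is zero, hence so is the flux along the other. By Lemmas~\ref{Lray} and~\ref{Lliou}, the function is constant. This proves \eqref{lin}.

\medskip\noindent
\emph{Fourth step: summation.} The exponent sum of $y$ in $\kappa$ is zero and $v$ is $1$-Lipschitz. So $(0,0,l)\kappa=(0,n_l,l)$ with $|n_l|\le\ell^2$. By the two previous steps, Lemma~\ref{Lproj} and \eqref{move}, we have in the limit
\begin{equation}\label{total}
|f(\kappa,\om)-f(e,\om)|\le\ell^2\sum_l|\lambda_l|+C\sqrt M\sum_\nu|\lambda_\nu|.
\end{equation}

All sums $\sum\pm h_l$ and $\sum\pm h_\nu$ are $4$-Lipschitz on $P_1\times\Omega$. The increments from $(z^j,\om)$ to $(z^jy,\om)$ give
$$\sum_l|\lambda_l|\,v(lz^j)\le C.$$
For $l\le2M$, the level $lz^j$ takes every value in $[0,M/2]$ as $j$ runs through $[-2M,2M]$. Averaging over these $j$, we get $\sum_l|\lambda_l|\le C/M$.

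If the label of $t$ at the site $\nu g$ is $t\rho^j$, the increment of $h_\nu$ from $(g,\om)$ to $(gt,\om)$ is $c_\nu\pm\lambda_\nu(j+\frac12)$. Hence $|\lambda_\nu|\le C/M$ for each $\nu$; we use this for the $\ell$ sites below the ramp. For the sites of the ramp, the absolute values of these increments have sum at most $C$, for every $g$. Average over representatives of the permutation group induced by $\langle r,d\rangle$ on the ramp. As in Proposition~\ref{P2}, inequality \eqref{elem} then gives $\sum_\nu|\lambda_\nu|\le C/M$. The proposition now follows from \eqref{total}.
\end{proof}

\subsection{Proof of Theorem~\ref{T2}}
By Lemma~\ref{Lcomp}, there is a separating $(P_0,\Ga)$-biset. Choose $M$ such that the bound in Proposition~\ref{P2} is at most $\varepsilon/3$. Composing with $P_1\times X_M$, we get a separating $(P_1,\Ga)$-biset $P_1\times\Omega$, which we keep fixed.

By Proposition~\ref{P3}, there is a sequence of combs, with new parameters, along which $\delta\to0$ for every $\kappa$ in the kernel of $P_1\to Q$. Compose $P_1\times\Omega$ with the $n$-th comb, and then with a separating $(P(B),P(\ZZ))$-biset from Lemma~\ref{Lcomp}. The result is separating. Let $\bar\Ga_n$ be the corresponding quotient of $\Ga$, as in Proposition~\ref{P1}. We claim that, for some $n$,
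\begin{equation}\label{half}
|f(k)-f(e)|\le\frac\varepsilon2\Lip(f)\qquad\text{for all}\quad f\in\LHF(\bar\Ga_n,\mu).
\end{equation}

Otherwise, choose $1$-Lipschitz counterexamples $f^n$ and decompose them by Proposition~\ref{P1}. For $\om\in\Omega$, let $f^n_\om$ be the sum of the pieces whose site has last coordinate $\om$. The value $f^n_\om(\ga)$ depends only on $(e,\om)\ga$, so $f^n_\om$ can be viewed as a function on $P_1\times\Omega$. Grouping its pieces according to their site in the comb shows that it is split by the comb.

After normalizing and passing to a subsequence, each $f^n_\om$ converges to a function $f_\om$ which factors through $Q\times\Omega$. All partial sums of $\sum f_\om$ are $2$-Lipschitz on $\Ga$, and the pieces $f^n_*$ take the same value at $k$ and $e$. Proposition~\ref{P2} gives $\lim|f^n(k)-f^n(e)|\le\varepsilon/3$, a contradiction.

Fix $n$ as in \eqref{half}, and compose the $n$-th biset with the biset $Z_q$ of Lemma~\ref{Lapprox}. This is a separating $(P(\ZZ),\Ga)$-biset. Let $\Ga'_q$ be the graded quotient of $\Ga$ which acts faithfully on it. Every element of $\Ga$ which is trivial in $\bar\Ga_n$ is trivial in $\Ga'_q$ for all large $q$. So a pointwise limit, as $q\to\infty$, of $1$-Lipschitz harmonic functions on the groups $\Ga'_q$ belongs to $\LHF(\bar\Ga_n,\mu)$. By \eqref{half} and compactness, $\Ga'=\Ga'_q$ has the required property for large $q$. \qed

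\subsection{Proof of Theorem~\ref{T1}}
The group $\Ga_0=P(\ZZ)$ is generated by $t,r,y$, and it is a separating biset over itself, with one site. Consider the triples $(\mu,k,1/m)$, where $\mu$ is a finitely supported symmetric probability measure on $\Ga_0$ with rational weights, $k\in K_{\Ga_0}$, and $m\ge1$. List them so that each one occurs infinitely often. If the measure in the $n$-th triple is admissible on $\Ga_n$, let $\Ga_{n+1}$ be the quotient given by Theorem~\ref{T2} for this triple. Otherwise, set $\Ga_{n+1}=\Ga_n$. Let $G$ be the direct limit of the groups $\Ga_n$, with its homomorphism $\chi$.

In each $\Ga_n$, the stabilizer of a site maps onto $P(\ZZ)$, which contains a non-abelian free group. If $G$ were virtually nilpotent, it would be finitely presented and hence equal to some $\Ga_n$. This is impossible.

An admissible measure on $G$ with rational weights lifts to a measure $\mu$ on $\Ga_0$ as above, and $\mu$ is admissible on $\Ga_n$ for all large $n$. Let $f\in\LHF(G,\mu)$ and $k\in K_G$. By construction, $|f(k)-f(e)|\le\Lip(f)/m$ for every $m$, so $f(k)=f(e)$. Applying this to the left translates of $f$, we see that $f$ factors through $\chi$. The increments of a Lipschitz harmonic function on $\ZZ$ are bounded and harmonic, hence constant. Therefore $f\in\RR1\oplus\RR\chi$. \qed

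\subsection{Proof of Corollary~\ref{C1}}
Bounded harmonic functions on $G$ are Lipschitz, hence constant. So $G$ is amenable \cite{KV}. Let $b$ be a harmonic cocycle with coefficients in an isometric representation $\pi$. The composition of $b$ with a continuous real linear form is a Lipschitz harmonic function vanishing at $e$, and so a multiple of $\chi$. Hence $b(g)=\chi(g)v$ with $v=b(t)$. The relation $b(gt)=b(g)+\pi(g)b(t)$ then gives $\pi(g)v=v$. \qed

\end{document}
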